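# HODGE INTEGRALS AND VOLUMES OF INVERTIBLE COHOMOLOGICAL FIELD THEORIES IN LARGE GENUS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find an explicit series which approximates the genus $g$ potential of invertible Cohomological Field Theories coefficient by coefficient. It gives the integral over $\overline M_{g,n}$ of any monomial in the classes $\psi_i$, $\kappa_a$ and $\lambda_k$, $k\le\epsilon g$, with relative error $O(1/g)$. The constants are absolute, and neither $n$ nor the number of factors is restricted. We also extend the Manin–Zograf asymptotic formula from Weil–Petersson volumes in fixed genus to a cone of invertible theories involving Hodge classes, and to all $g\ge2$, $n\ge0$ with $g+n\to\infty$.

**0. Introduction and summary.** Manin and Zograf [MZ] showed that, up to scaling, the invertible Cohomological Field Theories are the exponentials $e^l$ of the elements of a vector space $L$. By Teleman's classification [T], $L$ is spanned by the classes $\kappa_a$ and the Chern characters of the Hodge bundle. The potential on $L$ is therefore the generating function of all Hodge integrals. At the point $l=\kappa_1$, Theorem 6.1 of [MZ] gives, for fixed $g$,
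$$\frac1{n!}\int_{\overline M_{g,n}}e^{\kappa_1}\sim \mathrm{const}_g\; x_0^{-n}\,n^{(5g-7)/2},\qquad n\to\infty .$$

Much has been learned since. Mirzakhani and Zograf [MiZ] treated fixed $n$ and large $g$, up to a universal constant, which was determined in [W+] and [LX]. Wang et al. [W+] obtained a complete expansion of the Weil–Petersson volumes in $1/g$, uniform in $n$. For monomials in $\psi$-classes, Aggarwal [Ag] found the asymptotics when $n=o(\sqrt g)$, and Guo, Yang and Zagier [GYZ] removed the restriction on $n$ when all exponents are positive. These results do not involve the Hodge directions of $L$. In those directions there are closed formulas in special cases [FP] and upper bounds [Gr], [Ir]. We prove the following.

(A) One explicit series gives all the integrals
$$\int_{\overline M_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}\,\kappa_{a_1}\cdots\kappa_{a_m}\,\lambda_{k_1}\cdots\lambda_{k_p},\qquad k_j\le\epsilon g,$$
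with relative error at most $C/g$, where $\epsilon$ and $C$ are absolute (Theorem 2.1).

(B) In this range, replacing each $\lambda_1^{k_j}/k_j!$ by $\lambda_{k_j}$ lowers the logarithm of an integral by a quantity of exact order $\sum k_j^3/g^2$, up to $O(1/g)$ (Corollary 2.2). Since $\lambda_g^2=0$, the range is optimal apart from the value of $\epsilon$.

(C) For every $l$ in a natural cone of $L$, a single formula gives $\int_{\overline M_{g,n}}e^l$ asymptotically as $g+n\to\infty$, $g\ge2$ (Theorem 7.1). For $l=\kappa_1$ it contains the leading terms of both [MZ] and [W+].

We obtain leading terms only, and we do not determine the best $\epsilon$.

The proof works with majorants of formal series, and several of its ideas have precedents. The shape of the leading term agrees with the instanton predictions of [MSW]. The factorial growth of the Airy series was applied to $\psi$-classes in [GY] and [EGGGL]. The substitution in sec. 4 is the classical reduction to the Airy equation at a turning point. The induction in Lemma 3.2 is of the kind used for the Lovász local lemma. The coefficient extraction in sec. 7 uses the same two devices as [W+]: a positive factor, and a Poisson normalization for small $n$.

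**1. The potential.** We use the $\kappa$-classes of [AC], so that $\kappa_0=2g-2+n$, and $\lambda_k=c_k(\mathbb E)$, where $\mathbb E$ is the Hodge bundle. For odd $b$ put
$$\mu_b=\frac{(b+1)!}{B_{b+1}}\,\mathrm{ch}_b(\mathbb E),\qquad \beta_b=\frac{B_{b+1}}{b(b+1)},$$
with $B_j$ the Bernoulli numbers. Our $\mu_b$ is a multiple of the class so denoted in [MZ]. We have $\mu_1=12\lambda_1$, $\beta_1=\frac1{12}$, $\beta_3=-\frac1{360}$ and $|\beta_b|\le(b-1)!$. The even Chern characters vanish [Mu], so
$$\sum_k\lambda_ky^k=\exp\sum_b\beta_b\,y^b\mu_b. \tag{1}$$

For a sequence such as $s=(s_a)$ we write $s(\psi)=\sum s_a\psi^a$. Take variables $t_d$ $(d\ge0)$, $s_a$ $(a\ge1)$ and $r_b$, with $r_b=0$ for even $b$. Throughout, $g\ge2$ and $N=2g-2$. The potential with descendants is
$$\Phi_g(t,s,r)=\sum_{n\ge0}\frac1{n!}\int_{\overline M_{g,n}}\exp\Big(\sum s_a\kappa_a+\sum r_b\mu_b\Big)\prod_{i=1}^nt(\psi_i).$$

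We write $P\preceq P'$ if the absolute value of each coefficient of $P$ is at most the corresponding coefficient of $P'$. In particular, $P\succeq0$ means that $P$ has nonnegative coefficients. The letters $c,C$ denote positive constants, absolute unless stated otherwise, whose values may change.

Put
$$X(u)=\sum_{k\ge0}\frac{u^{k+1}}{(k+1)!}\,[\psi^k]e^{-s(\psi)}-\sum_{d\ge1}t_d\frac{u^d}{d!}.$$
Let $u$ be the formal solution of $X(u)=t_0$, and define $\sigma_a(t,s)$ by
$$\exp\Big(-\sum_{a\ge0}\sigma_a(t,s)\psi^a\Big)=\sum_{k\ge0}X^{(k+1)}(u)\,\psi^k .$$
The identity in the next lemma is a form of Theorem 4.1 of [MZ] and of the genus expansion of [IZ].

**1.1. Lemma.** *We have $\sigma_a(t,s)\succeq0$ for all $a\ge0$, and*
$$\Phi_g=\int_{\overline M_g}\exp\Big(\sum_{a\ge0}\sigma_a(t,s)\kappa_a+\sum r_b\mu_b\Big).$$

**Proof.** For independent variables $\sigma_a$ put $\Omega=\exp\sum_{a\ge0}\sigma_a\kappa_a$ and
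$$V_d=\sum_{a\ge0}\Big([\psi^a]\,\psi^{d-1}e^{\sigma(\psi)}\Big)\frac{\partial}{\partial\sigma_a}.$$
Let $\pi$ forget the last point. By [AC], $\kappa_a=\pi^*\kappa_a+\psi_{n+1}^a$ and $\pi_*\psi_{n+1}^{a+1}=\kappa_a$. Also $\psi_{n+1}\psi_i=\psi_{n+1}\pi^*\psi_i$. Hence
$$\pi_*\big(\Omega\,\psi_1^{d_1}\cdots\psi_n^{d_n}\psi_{n+1}^d\big)=V_d(\Omega)\,\psi_1^{d_1}\cdots\psi_n^{d_n} \tag{2}$$
if $d\ge1$ or if all $d_i$ vanish.

The Hodge classes are pulled back from $\overline M_g$. Forgetting first the points with positive exponents, we find that the rest of the integrand of $\Phi_g$ pushes forward to
$$\exp\Big(\sum_{d\ge1}t_dV_d\Big)\exp(t_0V_0)\,\Omega\,\Big|_{\sigma_0=0,\ \sigma_a=s_a}.$$
This is the value of $\Omega$ at the point reached from $s$ by flowing along $\sum_{d\ge1}t_dV_d$ and then along $t_0V_0$. The coordinates of that point are $\succeq0$, because the coefficients of the $V_d$ are.

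In the coordinates $\sum m_k\psi^k=e^{-\sigma(\psi)}$ we have
$$V_d\,m_k=-\delta_{k,d-1}\quad(d\ge1),\qquad V_0\,m_k=m_{k+1}/m_0. \tag{3}$$
So the first flow ends at $m_k=X^{(k+1)}(0)$, and the second at $m_k=X^{(k+1)}(u)$. ∎

**2. The leading term.** Put
$$\eta_d=\frac{\Gamma(5/2)}{\Gamma(d+3/2)}=\frac{3\cdot2^{d-1}}{(2d+1)!!},\qquad c_g=\frac1{4\pi}\Big(\frac9{32}\Big)^{g-1},$$
and define polynomials $\mathcal E_{ij}(r)$ by
$$\mathcal E(\psi,\psi')=\frac{1-e^{-r(\psi)-r(\psi')}}{\psi+\psi'}=\sum_{i,j\ge0}\mathcal E_{ij}\,\psi^i\psi'^j .$$
With $X$ and $u$ as in sec. 1, let
$$Q(w)=\frac{16}9\sum_{i,j}\eta_i\eta_j\,\mathcal E_{ij}\,w^{i+j+1},\qquad 
U(w)=\sum_{k\ge0}\eta_{k+1}w^k\,[\psi^k]\Big(e^{-r(\psi)}\sum_jX^{(j+1)}(u)\psi^j\Big).$$
Our approximation to $\Phi_g$ is
$$\Psi_g(t,s,r)=c_g\,(2g-3)!\;[w^{3g-3}]\;e^{Q(w)}\,U(w)^{2-2g}. \tag{4}$$

**2.1. Theorem.** *(a) There are absolute constants $\epsilon>0$, $C$ and $g_0$ with the following property. Let $g\ge g_0$ and $k_1,\dots,k_p\le\epsilon g$. Substitute $r_b=\beta_b(y_1^b+\dots+y_p^b)$ in (4). Then for all $n,m,p\ge0$, $d_i\ge0$ and $a_i\ge1$,*
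$$\int_{\overline M_{g,n}}\prod_{i=1}^n\psi_i^{d_i}\prod_{i=1}^m\kappa_{a_i}\prod_{j=1}^p\lambda_{k_j}
=(1+\vartheta)\,[y_1^{k_1}\cdots y_p^{k_p}]\,\frac{\partial^{\,n+m}\,\Psi_g}{\partial t_{d_1}\cdots\partial t_{d_n}\,\partial s_{a_1}\cdots\partial s_{a_m}}\bigg|_{t=s=0}$$
*with $|\vartheta|\le C/g$.*

*(b) Fix $b_0$ and put $r_b=0$ for $b>b_0$. For $g\ge g_0(b_0)$, every coefficient of $\Phi_g(t,s,r)$ is $1+\vartheta$ times the corresponding coefficient of $\Psi_g(t,s,r)$, with $|\vartheta|\le C(b_0)/g$.*

**2.2. Corollary.** *The constants $\epsilon$ and $g_0$ can be chosen so that the following also holds. In the range of Theorem 2.1(a), let $\alpha$ be any monomial in $\psi$- and $\kappa$-classes on $\overline M_{g,n}$. Put $k=\sum k_j$ and $\Lambda=g^{-2}\sum k_j^3$. Then*
$$e^{-C\Lambda-C/g}\int\alpha\,\lambda_1^k\ \le\ k_1!\cdots k_p!\int\alpha\,\lambda_{k_1}\cdots\lambda_{k_p}\ \le\ e^{-c\Lambda+C/g}\int\alpha\,\lambda_1^k .$$

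**2.3. Remark.** For $s=r=0$ and $t_0=0$, Theorem 2.1 is Theorem 1 of [GYZ]. If $r_1$ is the only nonzero Hodge parameter, then
$$Q(w)=\int_0^{4\sqrt{r_1w}}\frac{1-\cos v}{v}\,dv .$$
Up to sign, this is the mean number of short geodesics of Mirzakhani and Petri [MiP], continued to imaginary length.

The proofs occupy secs. 3–6.

**3. Positivity.** Until the end of sec. 6, $\sigma_1,\sigma_2,\dots$ are independent variables, $\sigma_0=0$, $\partial_a=\partial/\partial\sigma_a$ and $\sum m_k\psi^k=e^{-\sigma(\psi)}$. We give $\sigma_a$ and $r_a$ weight $a$, and $y_j$ weight $1$. Let $[P]_q$ be the part of $P$ of weight $q$, and let $\theta$ be the derivation which multiplies it by $q$. We abbreviate $Q(1)$ to $Q$.

For $\nu>0$ put $(\nu)_k=\nu(\nu+1)\cdots(\nu+k-1)$ and
$$f_\nu=\sum_{k\ge0}\frac{m_k}{(\nu)_k},\qquad G_\nu=-\log f_\nu,\qquad G=G_{5/2}.$$
Thus $e^{-G}=\sum\eta_{k+1}m_k$, and (4) becomes
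$$\Psi_g=e^{N\sigma_0(t,s)}\,c_g\,(N-1)!\,\big[e^{Q}e^{NG(\sigma+r)}\big]_{3g-3}\Big|_{\sigma=\sigma(t,s)} . \tag{5}$$

**3.1. Lemma.** *We have $G_\nu\succeq0$ for all $\nu>0$. Moreover,*
$$\eta_{a+1}\preceq\partial_aG\preceq\frac{3^a}{a!}(\partial_1G)^a,\qquad \partial_a\partial_bG\preceq\partial_aG\cdot\partial_bG,\qquad\partial_1G\preceq e^G .$$

**Proof.** From $\partial_am_k=-m_{k-a}$ we get $\partial_af_\nu=-f_{\nu+a}/(\nu)_a$. Also $f_\nu-f_{\nu+1}=\nu^{-1}\theta f_{\nu+1}$. Hence $\rho_\nu=f_{\nu+1}/f_\nu$ satisfies
$$\rho_\nu=\Big(1-\sum_{a\ge1}\frac{a\,\sigma_a}{(\nu)_{a+1}}\,\rho_{\nu+1}\cdots\rho_{\nu+a}\Big)^{-1},$$
which generalizes the continued fraction for a quotient of Bessel functions. By induction on the weight, the coefficients of $\rho_\nu$ are nonnegative and do not increase with $\nu$. Now
$$\partial_aG_\nu=\frac{\rho_\nu\cdots\rho_{\nu+a-1}}{(\nu)_a}=\frac{e^{G_\nu-G_{\nu+a}}}{(\nu)_a}.$$
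The first expression gives $G_\nu\succeq0$ and the two bounds for $\partial_aG$. The second gives
$$\partial_a\partial_bG_\nu=\partial_aG_\nu\,(\partial_bG_\nu-\partial_bG_{\nu+a}),\qquad \nu\,e^{G_{\nu+1}}\,\partial_1G_\nu=e^{G_\nu},$$
and these imply the remaining bounds. ∎

The $\beta_b$ alternate in sign, so positivity after the substitution of Theorem 2.1(a) needs a separate argument. We treat two cases together. Let $H$ be a series in $\sigma$.

*Case I.* The $r_b=\bar r_b$ are independent variables, $\hat H=\bar H=H$, and $M_0=1$.

*Case II.* Integers $k_j\le\epsilon g$ with $\sum k_j\le3g-3$ are fixed, and we compute modulo all $y_j^{k_j+1}$. We put
$$r_b=\beta_b\sum_jy_j^b,\quad\bar r_b=|\beta_b|\sum_jy_j^b,\quad\hat H=H(\sigma+r),\quad\bar H=H(\sigma+\bar r),\quad M_0=N/4 .$$

In both cases $H_1\preceq H_2$ implies $\hat H_1\preceq\bar H_2$. We put $E_M=e^{M\hat G}$.

**3.2. Lemma.** *If $\epsilon$ is small enough, the following hold for $M\ge M_0$.*

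*(a) $E_M\succeq0$, and $e^{i\bar G}E_{M-i}\preceq2^{i/2}E_M$ for $0\le i\le M$.*

*(b) In weights at most $3M$ we have $(\theta\bar G)E_M\preceq7E_M$ and $e^{\bar G}E_M\preceq e^7E_M$.*

*(c) In Case II, $e^{-Mr_1/10}E_M\succeq0$, and the series $\gamma_j=y_j\overline{\partial_1G}$ satisfy*
$$\frac M{24}\,\gamma_jE_M\preceq y_j\frac{\partial E_M}{\partial y_j}\preceq\frac M8\,\gamma_jE_M .$$
*In particular $\gamma_jE_M\preceq(24k_j/M)E_M$.*

**Proof.** In Case I everything follows from $0\preceq G\preceq\theta G$ and $\theta E_M=M(\theta G)E_M$.

In Case II put $\Xi=\sum_j\sum_{b\ge3}(3\gamma_j)^b$. Lemma 3.1 gives
$$y_j\preceq\tfrac52\gamma_j,\qquad b|\beta_b|\,y_j^b\,\overline{\partial_bG}\preceq(3\gamma_j)^b .$$
For $H\succeq0$, integration along the segment from $r$ to $\bar r$ gives $\bar H-\hat H\preceq2\sum_{b\ge3}\bar r_b\overline{\partial_bH}$. Using Lemma 3.1 again, we obtain
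$$\bar G-\hat G\preceq2\Xi,\qquad\overline{\partial_aG}-\widehat{\partial_aG}\preceq2\,\Xi\,\overline{\partial_aG}. \tag{6}$$
Since $y_j\,\partial\hat G/\partial y_j=\sum_bb\beta_by_j^b\,\widehat{\partial_bG}$, it follows that
$$y_j\frac{\partial\hat G}{\partial y_j}-\frac{\gamma_j}{12}\preceq\gamma_jZ_j,\qquad Z_j=\frac\Xi6+\sum_{b\ge3}3^b\gamma_j^{b-1}. \tag{7}$$

Let $E=e^{-\varkappa Mr_1}E_M$, with $\varkappa=0$ or $\frac1{10}$. We prove by induction on the total degree in $y$ that $E\succeq0$ and that $E$ satisfies the inequalities in (c). In degree zero this is Lemma 3.1.

Assume it in degrees less than $q$. We have $k_j/M\le4\epsilon$ and $\sum k_j/M\le6$. Repeated use of $\gamma_jE\preceq(24k_j/M)E$ therefore gives
$$Z_jE\preceq C\epsilon^2E\preceq\tfrac1{48}E$$
in those degrees. Now
$$y_j\frac{\partial E}{\partial y_j}=M\Big(y_j\frac{\partial\hat G}{\partial y_j}-\frac{\varkappa y_j}{12}\Big)E,\qquad \frac{\varkappa y_j}{12}\preceq\frac{\gamma_j}{48}.$$
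As $\gamma_j$ is divisible by $y_j$, (7) shows that in degree $q$ each coefficient of $y_j\,\partial E/\partial y_j$ lies between $M/24$ and $M/8$ times that of $\gamma_jE$. The latter is nonnegative. Every monomial of degree $q$ contains some $y_j$, so $E\succeq0$ in degree $q$. This proves (c) and the first claim in (a).

By (c), $\Xi E_M\preceq C\epsilon^2E_M$. So (6) gives
$$e^{i\bar G}E_{M-i}=e^{i(\bar G-\hat G)}E_M\preceq e^{2C\epsilon^2i}E_M,$$
which proves (a).

Lemma 3.1 gives $\theta\gamma_j\preceq\gamma_j(1+\theta\bar G)$. Hence $(\theta\Xi)E_M\preceq C\epsilon^2(1+\theta\bar G)E_M$, and by (6)
$$(\theta\bar G)E_M\preceq M^{-1}\theta E_M+\tfrac12(1+\theta\bar G)E_M .$$
This gives the first inequality in (b). The second follows since $\bar G\preceq\theta\bar G$. ∎

**4. Kappa classes.** For $\mathbf d=(d_1,\dots,d_n)$ and $\chi=2h-2+n>0$ put
$$K_h(\mathbf d)=\int_{\overline M_{h,n}}e^{\sum\sigma_a\kappa_a}\,\psi_1^{d_1}\cdots\psi_n^{d_n},\qquad 
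T_h(\mathbf d)=c_h\,(\chi-1)!\,\eta_{d_1}\cdots\eta_{d_n}\,[E_\chi]_{3h-3+n-\sum d_i}.$$
For $n=0$ we write simply $K_h$ and $T_h$.

We shall use twice the inequality
$$\sum_{j_1+\dots+j_v=J,\ j_i\ge0}2^{\,J-\max j_i}\;j_1!\cdots j_v!\ \le\ 12^{\,v-1}J!. \tag{8}$$
For $v=2$ it follows from $\binom Jj\ge4^j/(2j+1)$, valid for $j\le J/2$. The general case follows by iteration, because $J-\max j_i\le\sum_{i\ge2}\min(j_i,\,j_1+\dots+j_{i-1})$.

**4.1. Proposition.** *If $2h-2\ge2M_0$, then $\hat K_h-T_h\preceq(C/h)\,T_h$.*

**Proof.** We first recall the Witten–Kontsevich theorem in its Grassmannian form ([Ko], [KS], [IZ]; see [Al] for an exposition). Put
$$\mathsf a_k=(-1)^k\frac{\Gamma(k+\frac16)\Gamma(k+\frac56)}{2\pi\,2^k\,k!},\qquad\mathsf b_k=\frac{1+6k}{1-6k}\,\mathsf a_k,$$
and let $\mathsf A(S)=\sum\mathsf a_kS^{-k}$, $\mathsf B(S)=\sum\mathsf b_kS^{-k}$. Let $F=\sum_{h\ge0}F_h(t)$ be the generating function of $\psi$-integrals. Then $e^F$, in the times $t_d/(2d+1)!!$, is the tau function of
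$$W=\mathbb Q[z^2]\,\mathsf A(z^3/3)\oplus\mathbb Q[z^2]\,z\,\mathsf B(z^3/3)\subset\mathbb Q((z^{-1})).$$
We use this as follows. Put $\xi=\sum t_dz^{2d+1}/(2d+1)!!$. The space $W_t=e^{-\xi}W[[t]]$ contains unique series $\phi^i=z^i+O(z^{-1})$, $i=0,1$, and
$$e^{F(t-[z]-[z'])-F(t)}=\frac{\phi^0(z)\phi^1(z')-\phi^1(z)\phi^0(z')}{z'-z},\qquad[z]_d=\frac{(2d-1)!!}{z^{2d+1}} .$$
Differentiating in $z$ and putting $z'=-z$, we get
$$\sum_d\frac{(2d+1)!!}{z^{2d+1}}\frac{\partial F}{\partial t_d}=\frac12\Big((\phi^1)'(z)\,\phi^0(-z)-(\phi^0)'(z)\,\phi^1(-z)-1\Big). \tag{9}$$

Now take $t_0=t_1=0$ and $t_{k+1}=-m_k$ for $k\ge1$. By Lemma 1.1, (2) and (3), $\partial F_h/\partial t_d=K_h(d)$ for $h\ge2$ and $d\ge1$. Put
$$S=\frac{z^3}3-\xi=\frac{z^3}3\sum_k\eta_{k+1}m_k\Big(\frac{z^2}2\Big)^k,\qquad \zeta=(3S)^{1/3}.$$

We claim that $\mathsf A(S)$ and $z\mathsf B(S)$ belong to $W_t$. Let $D=d/d(z^2/2)$ and $\mathcal A(z)=z^{-1/2}e^{-z^3/3}\mathsf A(z^3/3)$. The classical Airy expansions say that
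$$D\mathcal A=-z^{1/2}e^{-z^3/3}\,\mathsf B(z^3/3),\qquad D^2\mathcal A=z^2\mathcal A .$$
So $z^{-1/2}e^{-z^3/3}W$ is stable under $D$. The series $\zeta/z$ lies in $\mathbb Q[z^2][[\sigma]]$ and equals $1$ at $\sigma=0$. Expand $\mathcal A(\zeta)$ and $(D\mathcal A)(\zeta)$ by Taylor's formula in powers of $(\zeta^2-z^2)/2$. This shows that $(\zeta/z)^{-1/2}e^\xi\mathsf A(S)$ and $(\zeta/z)^{1/2}e^\xi z\mathsf B(S)$ lie in $W[[\sigma]]$, and the claim follows.

We can now compute $\phi^i$. Start with $p_0=\phi_0=z^i$. For $k\ge1$, split the following sum into its negative and nonnegative powers of $z$, called $\phi_k$ and $-p_k$ respectively:
$$\sum_{j<k,\ i+j\text{ even}}\mathsf a_{k-j}S^{j-k}p_j+\sum_{j<k,\ i+j\text{ odd}}\mathsf b_{k-j}S^{j-k}p_j=\phi_k-p_k. \tag{10}$$
Give $z$ degree $1$ and $\sigma_a$ degree $-2a$. Then $\phi_k$ and $p_k$ have degree $i-3k$. So $p_k$ has the parity of $i+k$ as a function of $z$, and $\sum p_k$ converges in $\mathbb Q[z][[\sigma]]$. By (10),
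$$\sum_k\phi_k=\mathsf A(S)\sum_{i+j\text{ even}}p_j+\mathsf B(S)\sum_{i+j\text{ odd}}p_j\in W_t .$$
Hence $\phi^i=\sum_k\phi_k$.

The genus $h$ part of (9) is the part of degree $-3k$, where $k=2h-1$. Iterating (10), we write it as a sum over compositions $k=\ell_1+\dots+\ell_v$, each occurring at most $2(v+1)$ times. Apart from the differentiation in (9), a term is obtained by expanding each factor of $S^{-\ell_1}\cdots S^{-\ell_v}$ in powers of $z$ and multiplying the resulting products by scalars of modulus at most $\prod|\mathsf b_{\ell_i}|$. All $\phi_j$ with $j\ge1$ contain only negative powers of $z$. So in the coefficient of $z^{-2d-1}$ the differentiation contributes a factor at most $2d+1$.

For $d\ge1$, the terms with $v=1$ contribute to this coefficient exactly
$$|\mathsf a_k|\Big(1-\frac{2d}{6k-1}\Big)[z^{-2d-1}]S^{-k},\qquad\text{where }\ |\mathsf a_k|=\frac{(k-1)!}{2\pi\,2^k}\big(1+O(1/k)\big).$$

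For $v\ge2$, apply the substitution $H\mapsto\hat H$ and Lemma 3.2(a). If $\max\ell_i\ge k/2$, the largest factor is $\succeq0$, and we majorize the others by powers of $\bar S^{-1}$. Otherwise we majorize all factors in this way. In either case the product of the majorants is $\preceq2^{k-\max\ell_i}\hat S^{-k}$. Since $|\mathsf b_j|\le C2^{-j}(j-1)!$, (8) shows that the scalar factors, summed over all compositions with $v\ge2$, total at most
$$(2d+1)\,2^{-k}\sum_{v\ge2}C^v(k-v)!=O\big(d\,2^{-k}(k-2)!\big).$$

Finally $[z^{-2d-1}]\hat S^{-k}=3^k2^{-q}[E_k]_q$ with $q=3h-2-d$. We have thus proved that
$$\hat K_h(d)-T_h(d)\preceq(Cd/h)\,T_h(d),\qquad d\ge1. \tag{11}$$

By (3), $\sum_jm_jV_{j+1}=\partial/\partial\sigma_0$, so $(2h-2)K_h=\sum_jm_jK_h(j+1)$. Likewise $(2h-2)T_h=\sum_j\hat m_jT_h(j+1)$, because $\sum\eta_{j+1}m_j=e^{-G}$. Since $e^{\pm\hat G}\preceq e^{\bar G}$, (11) gives
$$\hat K_h-T_h\preceq\frac Ch\,c_h\,(2h-3)!\,\big[(1+\theta\bar G)\,e^{2\bar G}E_{2h-2}\big]_{3h-3}.$$
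Lemma 3.2(b) finishes the proof. ∎

**5. Marked points and nodes.** We next allow marked points, at a cost exponential in their number.

**5.1. Proposition.** *Let $\chi=2h-2+n>0$. In Case II assume that $2h-2\ge2M_0$. Then*
$$\hat K_h(\mathbf d)-T_h(\mathbf d)\preceq C^{n+1}\chi^{-1}\,T_h(\mathbf d).$$

**Proof.** Arrange $\mathbf d$ in nondecreasing order and use induction on $n$. For $h\ge2$ the induction starts with Proposition 4.1. For $(h,n)=(0,3)$ and $(1,1)$, the nonzero values of $K$ are $K_0(0,0,0)=1$, $K_1(1)=\frac1{24}$ and $K_1(0)=\frac{\sigma_1}{24}$. These are constant multiples of the corresponding $T$.

By (2), $K_h(\mathbf d,d)=V_dK_h(\mathbf d)$, where $\partial/\partial\sigma_0$ acts as multiplication by $\chi$. From (3) and $\eta_k=(k+\frac32)\eta_{k+1}$ we find, at $\sigma_0=0$,
$$V_d(\sigma_0+G)=\eta_d\,e^G+\delta_{d,0}\big(\theta G-\tfrac32\big). \tag{12}$$
Let $\hat V_d$ and $\bar V_d$ be obtained by applying the two substitutions to the coefficients of $V_d$. Then
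$$\hat K_h(\mathbf d,d)-T_h(\mathbf d,d)=\hat V_d\big(\hat K_h(\mathbf d)-T_h(\mathbf d)\big)+\big(\hat V_dT_h(\mathbf d)-T_h(\mathbf d,d)\big).$$

All weights here are at most $3\chi$. Lemma 3.2(b) gives $E_\chi\preceq e^{\bar G}E_{\chi+1}\preceq CE_{\chi+1}$ and, with (12),
$$\bar V_dE_\chi\preceq\chi\,\overline{V_d(\sigma_0+G)}\,E_\chi\preceq C\chi\,\eta_d\,E_{\chi+1}.$$
Thus $\bar V_dT_h(\mathbf d)\preceq C\,T_h(\mathbf d,d)$, and the induction hypothesis bounds the first term.

By (12), the second term vanishes for $d\ge1$. If $d=0$, then all $d_i=0$, and it equals
$$c_h(\chi-1)!\,\eta_0^n\,\Big(1-\frac n2\Big)[E_\chi]_{3h-2+n}\preceq\frac{C(n+1)}\chi\,T_h(\mathbf d,0).$$
This completes the induction. ∎

The coefficient $\mathcal E_{ij}$ is a signed sum of distinct coefficients of degree $q=i+j+1$ of $e^{-r(\psi)}e^{-r(\psi')}$. So it is majorized by $\mathcal E^*_{ij}=[\psi^q]e^{2\bar r(\psi)}$. Using $\eta_i\le\frac3{2\,i!}$ and $(a+b)!\ge a!\,b!$, we get
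$$Q\preceq\frac{16}9\sum\eta_i\eta_j\,\mathcal E^*_{ij}\preceq\sum_q\frac{4^q}{q!}[\psi^q]e^{2\bar r(\psi)}\preceq Q^*:=\exp\Big(2\sum_b\frac{4^b\bar r_b}{b!}\Big). \tag{13}$$

**5.2. Proposition.** *There is an entire function $\Theta\succeq0$, independent of all the data, such that in both cases*
$$\frac1{c_g(N-1)!}\int_{\overline M_g}\exp\Big(\sum\hat\sigma_a\kappa_a+\sum r_b(\mu_b-\kappa_b)\Big)-\big[e^QE_N\big]_{3g-3}\ \preceq\ \frac1g\,\big[\Theta(Q^*)E_N\big]_{3g-3}.$$

**Proof.** Mumford's formula [Mu] reads
$$\mu_b-\kappa_b=\tfrac12\,\iota_*\frac{\psi^b+\psi'^b}{\psi+\psi'},$$
where $\iota$ is the union of the gluing maps with one node and ordered branches. Its exponential is the standard sum over stable graphs (cf. [FP], [T]):
$$\exp\sum r_b(\mu_b-\kappa_b)=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\,\iota_{\Gamma*}\prod_{\text{edges}}\mathcal E(\psi,\psi').$$
Each $\kappa_a$ restricts to the sum of the $\kappa_a$ of the vertices. So the integral is a sum over graphs, with a factor $\mathcal E_{dd'}$ on each edge and a factor $\hat K_{h_i}(\mathbf d_i)$ at each vertex.

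Let $\Gamma$ have $\ell$ edges and $v\le\ell+1$ vertices, of genera $h_i$ and valences $n_i$. Put $\chi_i=2h_i-2+n_i$. Then $\sum\chi_i=N$ and $\sum(h_i-1)=g-1-\ell$. We claim that the contribution of $\Gamma$ is majorized by
$$\frac{C^{\ell+1}c_g}{|\mathrm{Aut}\,\Gamma|}\;2^{N-\max\chi_i}\prod_i(\chi_i-1)!\;\big[(Q^*)^\ell E_N\big]_{3g-3}. \tag{14}$$

In Case I this follows from Proposition 5.1 and (13). In Case II, the estimate of Case I bounds any vertex with $e^{\chi_i\bar G}$ in place of $E_{\chi_i}$. If a vertex with maximal $\chi_i$ has $2h_i-2\ge N/2$, use Proposition 5.1 there and this cruder bound elsewhere. Otherwise $N/2\le N-\max\chi_i+2\ell$, and we use the cruder bound everywhere. Lemma 3.2(a) gives (14) in both situations.

*Graphs with one vertex.* Here $|\mathrm{Aut}\,\Gamma|=2^\ell\ell!$ and $c_{g-\ell}=(32/9)^\ell c_g$. For $\ell\le N/4$, Proposition 5.1 shows that the contribution, divided by $c_g(N-1)!$, is
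$$\frac1{\ell!}\big[Q^\ell E_N\big]_{3g-3},\qquad\text{with an error}\ \preceq\frac{C^{\ell+1}}{N\,\ell!}\big[(Q^*)^\ell E_N\big]_{3g-3}.$$
For $\ell>N/4$ the same holds by (13) and (14), since $1\le4\ell/N$. This includes $\ell>g$, when there is no such graph. The main terms add up to $[e^QE_N]_{3g-3}$.

*Graphs with $v\ge2$ vertices.* It suffices to show that, for given $\ell$ and $v$,
$$\sum_\Gamma\frac{2^{N-\max\chi_i}}{|\mathrm{Aut}\,\Gamma|}\prod_i(\chi_i-1)!\ \le\ \frac{C^\ell\,(N-2)!}{(\ell!)^{1/3}} . \tag{15}$$
Counting pairings of half-edges, we bound the left side by
$$\frac{(2\ell)!}{v!\,2^\ell\,\ell!}\sum_{(n_i),(\chi_i)}2^{N-\max\chi_i}\prod_i\frac{(\chi_i-1)!}{n_i!}.$$
There are at most $4^\ell$ sequences $(n_i)$. Fix one and put
$$n_i'=\max(n_i-3,0),\qquad n'=\sum n_i',\qquad j_i=\chi_i-1-n_i'\ge0,\qquad J=\sum j_i=N-v-n'.$$
Then $N-\max\chi_i\le J-\max j_i+2\ell+v$, and
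$$\prod_i\frac{(\chi_i-1)!}{n_i!}\le\prod_i\binom{\chi_i-1}{j_i}j_i!\le\binom{N-v}J\prod_ij_i! .$$
By (8), the sum over $(\chi_i)$ is at most $C^\ell(N-v)!/n'!$. Also
$$(2\ell)!/n'!\le(2\ell)^{\min(3v,2\ell)}\le(2\ell)^{2v+2\ell/3}.$$
So the left side of (15) is at most
$$C^\ell\cdot\frac{\ell^v}{v!}\cdot\ell^v(N-v)!\cdot\frac{\ell^{2\ell/3}}{\ell!}.$$
Now $\ell^v/v!\le e^\ell$, $(N-v)!\le C^vN^{2-v}(N-2)!$ and $\ell\le3N/2$. This proves (15), and we may take $\Theta(x)=\sum_\ell C^{\ell+1}(\ell!)^{-1/3}x^\ell$. ∎

**6. Comparison with the leading term.** The series $e^Q$ has coefficients of both signs. It remains to show that the error in Proposition 5.2 is small relative to the main term. In this section all inequalities are taken in weights at most $3g-3$.

Let $R=\sum R_{\mathbf e}r^{\mathbf e}$ be an entire function of finitely many $r_b$, and let $\varkappa>0$. For exponents $p_b\le3N/2$,
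$$\frac{[r^{\mathbf p}]\,R\,e^{\varkappa N\sum r_b}}{[r^{\mathbf p}]\,e^{\varkappa N\sum r_b}}=\sum_{\mathbf e}R_{\mathbf e}\prod_b\frac{p_b(p_b-1)\cdots(p_b-e_b+1)}{(\varkappa N)^{e_b}}=R\Big(\frac{\mathbf p}{\varkappa N}\Big)+O_{R,\varkappa}\Big(\frac1N\Big), \tag{16}$$
because $0\le p^j-p(p-1)\cdots(p-j+1)\le j^2p^{j-1}$. If $R$ is positive at real points, this ratio lies between two positive constants for large $N$.

**6.1. Proof of Theorem 2.1.** For (b), take Proposition 5.2 in Case I and substitute $\sigma+r$ for $\sigma$. By Lemma 3.1, $e^{NG(\sigma+r)}$ is $e^{\varkappa N\sum r_b}$ times a series $\succeq0$, with $\varkappa=\eta_{b_0+1}$. Apply (16) to $R=e^Q$ and to $R=\Theta(Q^*)$. It follows that, coefficient by coefficient,
$$\int_{\overline M_g}e^{\sum\sigma_a\kappa_a+\sum r_b\mu_b}=c_g(N-1)!\,\big[e^Qe^{NG(\sigma+r)}\big]_{3g-3}\,\big(1+O(1/g)\big), \tag{17}$$
and that the main term is $\succeq0$. Such a relation survives the substitution $\sigma_a=\sigma_a(t,s)\succeq0$ and multiplication by $e^{N\sigma_0(t,s)}\succeq0$. Lemma 1.1 and (5) now give (b).

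In (a), both sides vanish if $\sum k_j>3g-3$. Otherwise we are in Case II. By (1) and the preceding argument, it is enough to prove (17) in the variables $\sigma,y$.

Lemma 3.2(c) gives $y_jE_N\preceq(60k_j/N)E_N$. With $\Lambda$ as in Corollary 2.2, so that $\Lambda/g\le3\epsilon^2$, we get
$$r_1E_N\preceq8E_N,\qquad\sum_{b\ge3}\frac{4^b\bar r_b}{b!}\,E_N\preceq\frac{C\Lambda}g\,E_N . \tag{18}$$
Hence $\Theta(Q^*)E_N\preceq CE_N$.

Let $Q_1$ be $Q$ with $r_b=0$ for $b\ge3$. By (13) and (18), $(e^Q-e^{Q_1})E_N\preceq C\epsilon^2E_N$. By Lemma 3.2(c), $E_N$ is $e^{Nr_1/10}$ times a series $\succeq0$. So (16), in the single variable $r_1$, gives $cE_N\preceq e^{Q_1}E_N\preceq CE_N$ for large $g$. These constants do not depend on $\epsilon$ once it is small. Decreasing $\epsilon$, we obtain
$$cE_N\preceq e^QE_N\preceq CE_N . \tag{19}$$
Proposition 5.2 now gives (17) with an absolute constant. ∎

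**6.2. Proof of Corollary 2.2.** By (2), $\alpha$ pushes forward to a nonnegative combination of $\kappa$-monomials on $\overline M_g$. So we may assume that $n=0$, and also that $k\le3g-3$.

In Case II replace $r_b$ by $\tau r_b$ for $b\ge3$, where $0\le\tau\le1$, and keep $\bar r$ unchanged. All the estimates above hold uniformly in $\tau$. At $\tau=0$, the class $\prod\lambda_{k_j}$ is replaced by $\lambda_1^k/\prod k_j!$. Fix a monomial $\sigma^{\mathbf m}y_1^{k_1}\cdots y_p^{k_p}$ of weight $3g-3$, and let $Y(\tau)$ be its coefficient in $e^QE_N$. By (17), it suffices to prove that
$$(c\Lambda-C/g)\,Y\le-Y'\le C\Lambda\,Y .$$

We have $\partial_\tau(e^QE_N)=(\partial_\tau Q+N\partial_\tau\hat G)\,e^QE_N$. By (13), (18) and (19), the term with $\partial_\tau Q$ contributes $O(\Lambda/g)Y$. By (6),
$$-\partial_\tau\hat G=\frac{\overline{\partial_3G}}{360}\sum_jy_j^3+Z,\qquad Z\preceq2\,\Xi^2+\sum_j\sum_{b\ge5}(3\gamma_j)^b .$$
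By Lemma 3.2(c) and (19), $Z$ contributes $O(\epsilon^2\Lambda)Y$ to $-Y'$. The first summand contributes at most $C\Lambda Y$, and at least our coefficient of $cN\sum y_j^3E_N$.

Lemmas 3.1 and 3.2 give
$$y_j\,\partial E_N/\partial y_j\preceq Ny_je^{\bar G}E_N\preceq CNy_jE_N .$$
Applying this three times, we see that our coefficient of $y_j^3E_N$ is at least $c\,k_j(k_j-1)(k_j-2)N^{-3}Y$. Finally,
$$\sum k_j(k_j-1)(k_j-2)\ge\tfrac29\sum k_j^3-3g .$$
The required inequalities follow for small $\epsilon$ and large $g$. ∎

**7. Volumes of invertible theories.** Fix a finite real combination $l=\sum s_a\kappa_a+\sum r_b\mu_b$ with
$$s_a\ge0\ \text{ and }\ s_a+r_a\ge0\ \text{ for all }a,\qquad s_1>0,\qquad s_1+r_1>0 . \tag{20}$$
The $r_b$ may be negative. From now on constants depend on $l$. Put $t_0=x$ and $t_d=0$ for $d\ge1$, so that $\Phi_g=\sum_n\frac{x^n}{n!}\int_{\overline M_{g,n}}e^l$.

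Let $u_0$ be the first positive zero of $X'$, and put $x_0=X(u_0)$. For $0\le x<x_0$ let $w(x)$ be the first positive critical point, in the variable $w$, of
$$H(x,w)=-\log\big(w^{3/2}U(w)\big).$$
Put
$$I(x)=H(x,w(x)),\qquad D_1(x)=w^2\frac{\partial^2H}{\partial w^2}\Big|_{w=w(x)},\qquad D_2(x)=1+\frac{xI''(x)}{I'(x)} .$$
The proof will show that these are well defined, and that $xI'(x)$ increases from $0$ to $\infty$. Finally, with $\alpha=\frac52(g-1)$, put
$$A_g=\Big(\frac{27}{50}\Big)^{g-1}\sqrt{\frac{15\pi}{2\alpha}}\;\frac{(\alpha/e)^\alpha}{\Gamma(\alpha)}\;\frac{\langle\tau_2^{3g-3}\rangle}{(3g-3)!},\qquad \langle\tau_2^{3g-3}\rangle=\int_{\overline M_{g,3g-3}}\psi_1^2\cdots\psi_{3g-3}^2 .$$

**7.1. Theorem.** *For $g\ge2$ and $n\ge0$ define $x\in[0,x_0)$ by $(2g-2)\,xI'(x)=n$. Then*
$$\int_{\overline M_{g,n}}e^l=A_g\,\frac{e^{Q(w(x))+(2g-2)I(x)}}{\sqrt{D_1(x)D_2(x)}}\,\Big(\frac{(2g-2)I'(x)}e\Big)^n\,(1+\varepsilon_{g,n}), \tag{21}$$
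*where $|\varepsilon_{g,n}|\le C/g$ uniformly in $n$, and $\varepsilon_{g,n}=O_g(n^{-1/2})$ for fixed $g$. In particular $\varepsilon_{g,n}\to0$ as $g+n\to\infty$. Moreover,*
$$A_g=\frac{c_g\,(2g-3)!}{\sqrt{2\pi(2g-2)}}\,\big(1+O(1/g)\big).$$

**7.2. Remark.** For a divisor class $l=a\kappa_1+b\lambda_1$, condition (20) reads $a>0$, $12a+b>0$. A class of this form which is nef on $\overline M_{0,4}$ and $\overline M_{1,1}$ has $a\ge0$ and $a+b\ge0$. So the theorem covers every nef divisor class in $L$ except the multiples of $\lambda_1$, whose volumes vanish for $n>0$. For $a=1$ we have $X(u)=\sqrt u\,J_1(2\sqrt u)$, the Bessel function of [MZ].

**7.3. Proof of Theorem 7.1.** We study the singularity at $x_0$, extract coefficients first in $w$ and then in $x$, and finally treat fixed genus.

*The singularity.* Write $f_\nu(u)$ for the value of $f_\nu$ at $\sigma_a=s_au^a$. Then $X'=f_1$ and $X=uf_2$. Since $e^{-s(\psi)}$ has finite order, $f_1$ is a nonconstant entire function of order less than one, so it has zeros. By Lemma 3.1 and Pringsheim's theorem, a zero of least modulus is positive. Thus $u_0$ exists.

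For $\nu>1$ and $0\le u\le u_0$,
$$f_\nu(u)=(\nu-1)\int_0^1(1-v)^{\nu-2}f_1(uv)\,dv>0 .$$
Hence $X''(u_0)=-\sum_as_au_0^{a-1}f_{a+1}(u_0)/(a-1)!<0$. Also $1/f_2$ has positive coefficients and converges beyond $u_0$.

The singular inversion theorem ([FS], Theorem VI.6) therefore applies to $u=x/f_2(u)$. It says that $u(x)$ has radius of convergence $x_0$, has no other singularity on $|x|=x_0$, and near $x_0$ is a holomorphic function of $\sqrt{x_0-x}$ with nonzero linear term.

Consequently the coefficient of $x^j$ in $\sigma_0(x)=\log u'(x)$ is asymptotic to $x_0^{-j}/2j$. It is positive for every $j\ge1$, because $\sigma_0'=e^{\sigma_0}\sigma_1\succeq s_1e^{\sigma_0}$. So
$$\sigma_0(x)\succeq-c\log(1-x/x_0). \tag{22}$$

*Extraction in $w$.* For an entire function $R(w)$ which is positive on $[0,\infty)$, put
$$P_R(x)=[w^{3N/2}]\,R(w)\,U(w)^{-N}.$$
By (20), the series $\sigma_a(x)+r_a$ have nonnegative coefficients. Substitute them for $\sigma_a$ in Case I of Proposition 5.2. As series in $x$,
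$$\frac{\Phi_g}{c_g(N-1)!}-P_{e^Q}\preceq\frac1g\,P_{\Theta(Q^*)}, \tag{23}$$
where $Q^*$ is evaluated at $\bar r_b=|r_b|w^b$.

By Lemma 3.1, $-\log U-\sigma_0(x)$ is a series in $x,w$ with nonnegative coefficients. Put $w=X'(u)\,\omega$ and $U=X'(u)\,\tilde U(u,\omega)$. Then $\tilde U$ is entire in both variables, and
$$\tilde U(u_0,\omega)=1+\tfrac25X''(u_0)\,\omega. \tag{24}$$

For each $u\in[0,u_0]$, the series $-\log\tilde U$ has nonnegative coefficients in $\omega$, and its linear coefficient is positive. If its radius of convergence is finite, that radius is a zero of $\tilde U$. So $-\omega\,\partial_\omega\log\tilde U$ increases from $0$ to $\infty$ and takes the value $\frac32$ exactly once. This point is a nondegenerate saddle point, and it is the unique maximum of $1/|\tilde U|$ on the circle through it.

These properties persist for $u$ in a complex neighbourhood $\mathcal U$ of the compact interval $[0,u_0]$. There $w$, $D_1$ and $I-\frac52\sigma_0$ are holomorphic functions of $u$, and $D_1\ne0$. Laplace's method gives, uniformly for $u\in\mathcal U$,
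$$P_R(x)=\frac{p(x)\,e^{NI(x)}}{\sqrt{2\pi N}}\big(1+O(1/N)\big),\qquad p(x)=\frac{R(w(x))}{\sqrt{D_1(x)}} . \tag{25}$$

The series $e^{-N\sigma_0}P_R$ is majorized by $e^{-N\sigma_0}P_{|R|}$, where $|R|$ has the absolute values of the coefficients of $R$. Together with (22) and (25), this gives for all $|x|<x_0$
$$|P_R(x)|\le\frac C{\sqrt N}\,e^{NI(|x|)}\Big(\frac{x_0-|x|}{|x_0-x|}\Big)^{cN}. \tag{26}$$

The function $H-\sigma_0$ is convex in $(\log x,\log w)$ and nondecreasing in $x$. Its minimum $I-\sigma_0$ over $w$ is therefore convex and nondecreasing in $\log x$. By (22), $I'(0)>0$, the function $xI'$ increases from $0$ to $\infty$, and
$$(x\partial_x)^2I\ge cx\,(x_0-x)^{-2}. \tag{27}$$

*Extraction in $x$.* Let $NxI'(x)=n$. We claim that, for large $N$ and uniformly in $n$,
$$P_R^{(n)}(0)=\frac{p(x)\,e^{NI(x)}}{\sqrt{2\pi N\,D_2(x)}}\Big(\frac{NI'(x)}e\Big)^n\big(1+O(1/N)\big). \tag{28}$$
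For $n=0$ this is (25). For $n\ge1$ we use Cauchy's formula on the circle of radius $x$. Fix a small $x_1>0$.

Suppose that $x\le x_1$. Then (25) holds on the whole circle. Consider, for small complex $v$,
$$J_n(v)=\sqrt{\frac{nD_2(v)}{2\pi}}\int_{-\pi}^\pi\frac{p(ve^{i\varphi})}{p(v)}\exp\Big(n\,\frac{I(ve^{i\varphi})-I(v)}{vI'(v)}-in\varphi\Big)d\varphi .$$
The exponent is $n$ times a small perturbation of $e^{i\varphi}-1-i\varphi$ which still has a double zero at $\varphi=0$. So the integrand is $O(e^{-cn\varphi^2})$, and $J_n=1+O(1/n)$ uniformly in a fixed disc. As $J_n$ is holomorphic, Schwarz's lemma gives
$$J_n(x)=J_n(0)+O(x/n)=\frac{\sqrt{2\pi n}\,(n/e)^n}{n!}+O(1/N).$$
By Cauchy's formula,
$$\frac{P_R^{(n)}(0)}{n!}=\frac{p(x)\,e^{NI(x)}x^{-n}}{\sqrt{2\pi N}\sqrt{2\pi nD_2(x)}}\big(J_n(x)+O(1/N)\big), \tag{29}$$
and (28) follows.

Suppose that $x\ge x_1$, so that $n\ge cN$. Put $\delta=x_0-x$ and parametrize the circle as $xe^{i\delta v}$. In a fixed complex disc around $v=0$, the functions $p(xe^{i\delta v})/p(x)$ and
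$$I(xe^{i\delta v})-I(x)-i\delta v\,xI'(x)$$
are holomorphic and uniformly bounded. The latter has a double zero at $v=0$, with second derivative at most $-c$ by (27). On the rest of the circle, (26) bounds the normalized integrand by $C(1+cv^2)^{-cN}$. Laplace's method gives (29) with $1$ in place of $J_n(x)$, and Stirling's formula gives (28).

Since $w(x)$ is bounded, (23) and (28) prove (21) for large $g$, with error $O(1/g)$ and with $c_g(N-1)!/\sqrt{2\pi N}$ in place of $A_g$.

*Fixed genus.* Put $m_0=X'(u)$ and $m_1=X''(u)$. By Lemma 1.1 and homogeneity,
$$\Phi_g=m_0^{-5(g-1)}\int_{\overline M_g}\exp\Big(\sum_{a\ge1}m_0^a\,\sigma_a(x)\,\kappa_a+\sum m_0^b\,r_b\,\mu_b\Big).$$
The integral is entire in $u$. At $u_0$ the Hodge terms vanish, and $\exp(-\sum_{a\ge1} m_0^a\sigma_a\psi^a)$ becomes $1+m_1\psi$. By Lemma 1.1 with $t_2=-m_1$, the integral equals $(-m_1)^{3g-3}\langle\tau_2^{3g-3}\rangle/(3g-3)!$ there.

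By (24), up to factors $1+O(\sqrt{x_0-x})$ we have
$$e^{-2I}=\tfrac{27}{50}\,m_0^5\,(-m_1)^{-3},\qquad D_1=\tfrac{15}4,\qquad e^{Q(w(x))}=1 .$$
With the same accuracy, and with some $a_g>0$,
$$e^{NI}=a_g\Big(1-\frac x{x_0}\Big)^{-\alpha},\qquad\Phi_g=\Big(\frac{27}{50}\Big)^{g-1}\frac{\langle\tau_2^{3g-3}\rangle}{(3g-3)!}\,e^{NI}.$$
Singularity analysis ([FS], Chapter VI) gives
$$\int_{\overline M_{g,n}}e^l=\Big(\frac{27}{50}\Big)^{g-1}\frac{\langle\tau_2^{3g-3}\rangle}{(3g-3)!}\;\frac{a_g\,n!\,n^{\alpha-1}}{\Gamma(\alpha)\,x_0^n}\,\big(1+O_g(n^{-1/2})\big).$$

On the other hand, up to factors $1+O_g(n^{-1/2})$, the saddle point satisfies
$$1-\frac x{x_0}=\frac\alpha n,\qquad D_2(x)=\frac n\alpha,\qquad\Big(\frac{NI'(x)}e\Big)^n=\frac{n!\,e^\alpha}{\sqrt{2\pi n}\;x_0^n}.$$
Substituting these in (21), we find that $\varepsilon_{g,n}=O_g(n^{-1/2})$ for the stated value of $A_g$.

Letting $n\to\infty$ in the uniform estimate now gives the asymptotic formula for $A_g$. Hence $|\varepsilon_{g,n}|\le C/g$ for large $g$. For each of the finitely many remaining genera, $\varepsilon_{g,n}$ is bounded in $n$. ∎
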